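\documentclass[]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}

\title{One-ended Borel Anosov subgroups and Borel Morse embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct one-ended Borel Anosov subgroups of $\SL(7,\R)$ which are not virtually surface groups. They lie in the split group $G_2$ and fall into infinitely many quasi-isometry classes. Thus a Borel Anosov group need not be virtually a free product of free groups and surface groups. We also show that coarse geometry alone excludes no hyperbolic group: each one admits a Borel Morse embedding, not necessarily equivariant, into some $\SL(d,\R)$.
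\end{abstract}

\maketitle

\section{Introduction}

Anosov subgroups \cite{Lab,GW} are the discrete subgroups of semisimple Lie groups which behave most like convex cocompact groups in rank one. By \cite{KLP17,BPS}, a finitely generated subgroup of $\SL(d,\R)$ is \emph{$k$-Anosov} when the ratio of its $k$th and $(k+1)$st singular values grows exponentially in word length. It is \emph{Borel Anosov} when this holds for every $k$. Many hyperbolic groups are $1$-Anosov, but requiring all the gaps at once is a severe constraint, and it led to the following question (see \cite[\S7]{CT}).

\begin{question}[Sambarino]\label{q}
Must a Borel Anosov subgroup of $\SL(d,\R)$ be virtually free or virtually a surface group?
\end{question}

The answer is yes for $d\not\equiv0,\pm1 \bmod 8$, by work of Canary--Tsouvalas \cite{CT}, Tsouvalas \cite{Tso} and Dey \cite{Dey}. It is also yes for subgroups of $\mathrm{Sp}(2n,\R)$, by Dey--Greenberg--Riestenberg \cite{DGR} and Pozzetti--Tsouvalas \cite{PT}. The arguments of \cite{Dey,DGR} use only that the limit set is antipodal. In the remaining dimensions this information is insufficient: Evans--Riestenberg \cite{ER} found antipodal spheres of dimension at least two in the full flag manifolds. Their spheres do not come with group actions.

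A Borel Anosov surface group whose limit circle is not maximally antipodal can virtually be enlarged to a free product, as explained in \cite[\S2.2]{DGR}. That operation creates no new one-ended groups. The structural content of Question~\ref{q} is therefore whether surface groups are the only one-ended building blocks. We show that they are not.

\begin{theorem}\label{thm:main}
For every $q\ge2$ there are a closed orientable hyperbolic surface $S$ and a simple closed geodesic $c\subset S$ with the following property. Let $\Gamma_q$ be the fundamental group of $q$ copies of $S$ identified along $c$. Then $\Gamma_q$ is isomorphic to a Borel Anosov subgroup of $\SL(7,\R)$ contained in the split group $G_2$.

The groups $\Gamma_q$ are one-ended, are not virtually surface groups, and represent infinitely many quasi-isometry classes.
\end{theorem}

By the results above, $7$ is the smallest dimension in which this can happen. The surface groups that we glue are not Hitchin. Other non-Hitchin Borel Anosov surface groups appear in \cite{Bar,BD,YZ}.

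\medskip

The groups $\Gamma_q$ have cohomological dimension two and split over $\Z$. We do not know whether Borel Anosov groups of larger cohomological dimension exist; see \cite{CT,Li} for upper bounds in a fixed Lie group. Our second result shows that a bound independent of $d$ cannot come from the coarse geometry of an orbit. A \emph{Borel Morse map} is a map satisfying the same singular value estimates as the orbit map of a Borel Anosov group (Definition~\ref{def:morse}).

\begin{theorem}\label{thm:main2}\leavevmode
\begin{enumerate}
\item[(i)] If $n\ge1$, $d>1$ and $d\equiv0,\pm1 \bmod 2^{6n+2}$, then there is a Borel Morse map $\HH^{n+1}\to\SL(d,\R)$.
\item[(ii)] The Cayley graph of every hyperbolic group admits a Borel Morse map into $\SL(d,\R)$ for some $d$.
\end{enumerate}
\end{theorem}

A Borel Morse map of $\HH^{n+1}$ has an antipodal $n$-sphere as its boundary \cite{KLP18}. Part (i) thus strengthens the existence of high-dimensional antipodal spheres \cite{ER}: the spheres can be made uniformly antipodal at all scales.

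\subsection*{Outline of the paper}
In \S\ref{sec:prelim} we give three criteria for singular value gaps.

Theorem~\ref{thm:main} is proved in \S\ref{sec:g2}. We shear a Fuchsian representation into $G_2$ along a lamination. As in the positive representations of Fock--Goncharov \cite{FG}, the transition matrices preserve a cone, although they are not totally positive. The main new point is that oscillating shears, averaged near a closed leaf, confine the limit lines there to an arbitrarily narrow sector. This leaves room for rotated copies of the surface through the same leaf. A perturbation argument in the spirit of \cite{Sul,Wei} makes the leaf regular, and a virtual amalgamation of the kind introduced in \cite{BC} (see \cite{DK} in higher rank) finishes the proof.

Theorem~\ref{thm:main2} is proved in \S\ref{sec:morse}. It combines Clifford multiplication, which is also the source of the examples in \cite{FRS,ER}, with an Assouad snowflake \cite{Ass} lifted to a nilpotent group, as in rough path theory \cite{LV}.

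\section{Preliminaries}\label{sec:prelim}

For $g\in\GL(d,\R)$ with singular values $\sigma_1\ge\dots\ge\sigma_d$, put $\alpha_k(g)=\log(\sigma_k/\sigma_{k+1})$. If $\alpha_k(g)>0$, let $U_k(g)$ be the span of the $k$ longest axes of the image of the unit ball. Let $p_k(g)$ be the upper right $k\times k$ minor of $g$.

\begin{definition}\label{def:morse}
Let $Y$ be a geodesic metric space. A map $f\colon Y\to\GL(d,\R)$ is \emph{$k$-Morse} with constants $c,C>0$ if, for all $y,y'\in Y$,
\begin{equation}\label{eq:morse}
\|f(y)^{-1}f(y')\|\le C \ \text{ when } d(y,y')\le1,\qquad
\alpha_k\big(f(y)^{-1}f(y')\big)\ge c\,d(y,y')-C .
\end{equation}
It is \emph{Borel Morse} if it is $k$-Morse for every $k$.
\end{definition}

The conditions for $k$ and $d-k$ are equivalent. Multiplying the values of $f$ on the right by elements of a compact set changes only the constants. We use the following known facts.

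\begin{enumerate}
\item[(F1)] A representation of a group acting geometrically on $Y$ is $k$-Anosov if and only if its orbit map $f$, extended coarsely to $Y$, is $k$-Morse \cite{KLP17,BPS}. It then has finite kernel and transverse boundary maps $\xi^k,\xi^{d-k}$. Along a ray from the base point to $x$, the subspace $U_k(f(y))$ tends to $\xi^k(x)$ at a rate controlled by the constants. The condition is open, and the boundary maps vary continuously with the representation \cite{GW}.
\item[(F2)] Given $d,k,c,C$, there are $L,c',C'$ such that a map satisfying \eqref{eq:morse} whenever $d(y,y')\le L$ is $k$-Morse with constants $c',C'$. This combines the Morse lemma \cite{KLP18} and the local-to-global principle \cite{KLP25}.
\item[(F3)] If $U_k(h)$ and $U_{d-k}(g)$ make an angle at least $\varepsilon$, then $\alpha_k(g^{-1}h)\ge\alpha_{d-k}(g)+\alpha_k(h)-C(\varepsilon)$ \cite[Appendix A]{BPS}.
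\end{enumerate}

We also use Birkhoff's theorem \cite{Bir}: if one properly convex cone has Hilbert diameter $\Delta<\infty$ in another, then the inclusion contracts the Hilbert metrics by the factor $\tanh(\Delta/4)$.

\subsection{Horospherical maps}
We write $\HH^{n+1}=\R^n\times\R_{>0}$.

\begin{lemma}\label{lem:horo}
Let $a(y)=\diag(y^{D_1},\dots,y^{D_d})$, where $D_1\ge\dots\ge D_d$, $D_k>D_{k+1}$ and $D_{d-k}>D_{d-k+1}$. Let $\mathcal K$ be a compact set of unipotent upper triangular matrices on which $p_k$ does not vanish. Suppose that $u\colon\R^n\to\GL(d,\R)$ satisfies
\[
a(\ell)^{-1}u(x)^{-1}u(x')a(\ell)\in\mathcal K\qquad\text{whenever }\ell=|x-x'|>0 .
\]
Then $f(x,y)=u(x)a(y)$ is $k$-Morse, with constants depending only on $a$ and $\mathcal K$.
\end{lemma}

\begin{proof}
The case $x=x'$ is clear. Otherwise $g=f(x,y)^{-1}f(x',y')$ equals $a(\ell/y)\,\kappa\,a(y'/\ell)$ with $\kappa\in\mathcal K$. If $\ell\le\max(y,y')$, the distance between the two points is $|\log(y'/y)|+O(1)$. In this case $g$ is $a(y'/y)$ times a bounded matrix on one side, because conjugation by $a(s)$ with $s\le1$ does not expand upper triangular matrices.

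If $\ell>\max(y,y')$, the distance is $\log(\ell/y)+\log(\ell/y')+O(1)$. The corner entry of $\wedge^kg$ gives
\[
\|\wedge^kg\|\ge|p_k(\kappa)|\,\|\wedge^ka(\ell/y)\|\,\|\wedge^ka(y'/\ell)\| .
\]
Bound $\|\wedge^{k\pm1}g\|$ above by submultiplicativity, and use
\[
\alpha_k(g)=2\log\|\wedge^kg\|-\log\|\wedge^{k-1}g\|-\log\|\wedge^{k+1}g\|.\qedhere
\]
\end{proof}

\subsection{Two criteria for Anosov representations}
In this subsection $\Gamma$ is a cocompact discrete group of isometries of $\HH^2$, and $o\in\HH^2$. Given a representation $\rho$, call a line $l$ \emph{attracting at $x\in\partial\HH^2$} if there are $g_n\in\Gamma$ such that $g_no\to x$ within bounded distance of a ray, $\alpha_1(\rho(g_n))\to\infty$, and $U_1(\rho(g_n))\to l$.

\begin{lemma}\label{lem:ss}
Let $\rho\colon\Gamma\to\mathrm O(3,4)$ be $2$-Anosov. Suppose that each $\Gamma$-orbit of pairs of distinct boundary points contains a pair $(x,y)$ admitting non-orthogonal attracting lines $l_x,l_y$. Then $\rho$ is $1$-Anosov.
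\end{lemma}

\begin{proof}
Over the geodesic flow of a manifold cover of $\Gamma\backslash\HH^2$, consider the plane bundle whose fiber along the geodesic from $x$ to $y$ is $\xi^2(x)$. A continuous norm on it is comparable, near $go$, to $\|\rho(g)^{-1}v\|$. By (F1) and transversality, the two singular values of the linear flow along a geodesic segment are comparable to $\sigma_1$ and $\sigma_2$ of the corresponding group element. Rescale the linear flow to preserve area.

Along the sequence defining $l_x$, the rescaled norm of any $v\in\xi^2(x)\setminus l_x$ is comparable to $(\sigma_1/\sigma_2)^{1/2}$, and so is unbounded. Along the sequence defining $l_y$, the same is true of any $v\notin l_y^\perp$. Hence no nonzero vector has a bounded full orbit. A linear flow with this property over a compact chain recurrent base has an exponential dichotomy \cite{SS,Sel}. Since our flow preserves area, the stable and unstable bundles both have rank one. Thus $\sigma_1/\sigma_2$ grows exponentially.
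\end{proof}

\begin{lemma}\label{lem:amalgam}
Let $\gamma\in\Gamma$ be a hyperbolic translation with fixed points $\gamma^\pm$. Let $\rho_1,\dots,\rho_q$ be $k$-Anosov representations which agree on $\gamma$. Suppose that $\xi_i^k(x)$ is transverse to $\xi_j^{d-k}(x')$ whenever $i\ne j$ and $x,x'\notin\{\gamma^\pm\}$. Let $\Pi<\Gamma$ be a closed orientable surface subgroup for which the axis of $\gamma$ projects to a simple closed geodesic $c$ with a sufficiently wide collar. Then the $\rho_i$ induce a $k$-Anosov representation of the amalgam of $q$ copies of $\Pi$ along $\pi_1(c)$, provided $\pi_1(c)\subset\langle\gamma\rangle$.
\end{lemma}

\begin{proof}
Glue $q$ copies of $\HH^2$ along the axis, take $o$ on the axis, and define $f$ on the $i$th copy by the orbit map of $\rho_i$. We claim that $f$ is $k$-Morse. Let $y,y'$ lie in different copies $i,j$. Applying a power of $\gamma$, assume that $y$ projects to a fixed compact segment of the axis. If $y$ or $y'$ is within a fixed distance of $o$, the estimate follows from that for one copy. Otherwise $U_{d-k}(f(y))$ is close to $\xi_i^{d-k}(x)$, with $x$ in a compact set missing $\gamma^\pm$, and $U_k(f(y'))$ is close to some $\xi_j^k(x')$. These subspaces are uniformly transverse, since $\xi_j(\gamma^\pm)=\xi_i(\gamma^\pm)$. The claim follows from (F3).

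The amalgam acts geometrically on a tree of hyperbolic planes, to which we extend the maps on the individual planes equivariantly. If the collar is wide enough, each ball of radius $L$ lies in a translate of the space just considered. The constants for that space do not depend on $\Pi$, so (F2) applies.
\end{proof}

\section{\texorpdfstring{Borel Anosov subgroups of $G_2$}{Borel Anosov subgroups of G2}}\label{sec:g2}

\subsection{An invariant cone}\label{sec:cone}
Let $M$ be the space of symmetric matrices $n=\left(\begin{smallmatrix}n_1&n_2\\n_2&n_3\end{smallmatrix}\right)$. Let $V=\R^2\oplus M\oplus\R^2$. We write $v=(t,n,b)$ and call $t$ and $b$ the \emph{top} and \emph{bottom} components. Put
\[
(n,n')=n_2n_2'-\tfrac12(n_1n_3'+n_3n_1'),\qquad
\langle v,v'\rangle=t\cdot b'+b\cdot t'-(n,n').
\]
The second form has signature $(3,4)$. It is preserved by $a(y)v=(yt,n,y^{-1}b)$ and by the action $gv=(g^{-T}t,g^{-T}ng^{-1},gb)$ of $\SL(2,\R)$. Let $m(\mu)=\diag(\mu^{-1},\mu)\in\SL(2,\R)$.

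We identify a binary cubic $x_0s^3+3x_1s^2+3x_2s+x_3$ with the map $X\colon\R^2\to M$ given by $Xe_1=(x_0,x_1,x_2)$ and $Xe_2=(x_1,x_2,x_3)$. With $X^*$ the adjoint, put
\[
\widehat X(t,n,b)=(X^*n,Xb,0).
\]
The matrix $X^*X$ is the Hessian covariant of the cubic, and its determinant is a positive multiple of the discriminant.

This is the decomposition of the seven-dimensional representation of the split group $G=G_2$ under its contact grading. The degree $0$ part of $\mathfrak g$ is the $\mathfrak{gl}_2$ above. The degree $\pm1$ parts are the four-dimensional irreducible $\SL(2,\R)$-submodules of the corresponding parts of $\mathfrak{so}(V)$; in particular $\mathfrak g_1=\{\widehat X\}$. The weights of $V$ have the form $\pm\lambda_1,\pm\lambda_2,\pm(\lambda_1-\lambda_2),0$. Hence $\alpha_3=\alpha_1$ on $G$, for a compatible inner product. \emph{A representation into $\pm G$ is therefore Borel Anosov as soon as it is $1$-Anosov and $2$-Anosov.}

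Consider the cubics
\[
X_\mu=(\mu^3,\mu,-\mu^{-1},-\mu^{-3}),\qquad \widehat X_\mu=\Ad(m(\mu))\widehat X_1 .
\]
We have $X_1^*X_1=2I$. Put $E^+=\widehat X_1$ and $E^-(t,n,b)=(0,X_1t,X_1^*n)$. The operator $E^-$ lies in $\mathfrak g_{-1}$, because the composition of $X_1$ with a quarter turn is again a cubic. The pair $E^\pm$ defines a homomorphism $\iota\colon\operatorname{Isom}(\HH^2)\to\pm G$. It sends
\[
z\mapsto z+x,\qquad z\mapsto \frac z{z+1},\qquad z\mapsto yz,\qquad z\mapsto-\bar z,\qquad z\mapsto-1/z
\]
to $e^{xE^+}$, $e^{E^-}$, $a(y)$, $r$, $w$, respectively, where
\[
r(t,n,b)=(t,-n,b),\qquad w(t,n,b)=(b,(n_3,-n_2,n_1),t).
\]
Note that $w\,m(\mu)\,w^{-1}=m(\mu)^{-1}$.

Let $\R^2_+$ be the closed positive quadrant, and set
\[
\cD=\{n:\ n_1\ge0\ge n_3,\ n_2^2\le-n_1n_3\},\qquad \cC=\R_+^2\times\cD\times\R_+^2 .
\]
The cone $\cD$ is round and $m(\mu)$-invariant, and the vectors $X_\mu e_i$ lie on its boundary. By the inequality of arithmetic and geometric means, $(n,n')\ge0$ for $n,n'\in\cD$. Consequently
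\begin{equation}\label{eq:cone}
a(y),\ m(\mu),\ wr,\ \widehat X_\mu,\ E^-\ \text{ map $\cC$ into $\cC$},\qquad \langle\cC,r\cC\rangle\ge0 .
\end{equation}

\begin{lemma}[Key Lemma]\label{lem:key}
Let $\tau>0$ and $\cosh2\tau<2$.
\begin{enumerate}
\item[(i)] $X^*X$ is positive definite for every $X$ in the convex hull of $\{X_\mu:|\log\mu|\le\tau\}$.
\item[(ii)] Let $W=\frac12(X_{e^\tau}+X_{e^{-\tau}})$ and $Q=W^*W$. Measured in the inner product $Q$, the angle $\omega$ of $\R^2_+$ satisfies $\cos\omega=\cosh2\tau-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cubic $X_\mu$ has positive leading coefficient and is negative at $0$. At $-1$ it takes the value $(\mu+\mu^{-1})(4-\mu^2-\mu^{-2})>0$. Every convex combination therefore has three distinct real roots, so $\det X^*X>0$. Since also $(Xe_1,Xe_1)>0$, this proves (i).

With $\kappa=2\cosh2\tau$, the cubic $W$ is a multiple of $(\kappa-1,1,-1,1-\kappa)$. The Hessian of the latter has diagonal entries $\kappa$ and off-diagonal entries $\kappa(\kappa-2)/2$. This proves (ii).
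\end{proof}

Thus $\omega$ can be made as small as we like while (i) remains true. Identify the bottom plane, with the inner product $Q$, with $\C$, so that $\R^2_+=\{|\arg b|\le\omega/2\}$. Let $k_\theta\in\SL(2,\R)$ be the corresponding rotation. The cubic $W$ is equivalent under $\GL^+(2,\R)$ to $X_1$. The map $X_1$ is conjugate-linear onto the plane of traceless matrices, on which rotations act with twice their angle. It follows that, for $b,b'$ in the bottom plane,
\begin{equation}\label{eq:pair}
\big\langle k_\theta e^{s\widehat W}b,\ e^{s'\widehat W}b'\big\rangle=\re\big(\zeta\, b\,\overline{b'}\big),\qquad
\zeta=\tfrac12(s^2+s'^2)e^{i\theta}-ss'e^{-2i\theta}.
\end{equation}
If $0<|\theta|\le\pi/12$ and $(s,s')\ne(0,0)$, then $\re\zeta>0$, since $\cos\theta>\cos2\theta>0$.

Fix $q$ and distinct $\theta_1,\dots,\theta_q\in[0,\pi/12]$. The number $\zeta$ does not depend on $\tau$. So we may fix $\tau$ such that
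\begin{equation}\label{eq:narrow}
\omega<\pi/6,\qquad \omega+|\arg\zeta|<\pi/2\quad\text{for all $(s,s')\neq(0,0)$ and $\theta=\theta_i-\theta_j$, $i\ne j$}.
\end{equation}
Let $\Sigma=\{|\arg b|\le\pi/6\}$. Apart from the origin, $\R^2_+$ lies in the interior of $\Sigma$, and $Q\Sigma$ lies in the interior of $\R^2_+$.

\subsection{Sheared surface groups}
Let $N$ be large and $\lambda=\exp(N^{-2})$. Throughout, $o(1)$ refers to $N\to\infty$.

Take an ideal polygon cut into triangles $T_1,\dots,T_N$ by a zigzag of diagonals, and glue each of its sides to itself by a half-turn. Choose all hyperbolic shear parameters equal to $\log\lambda$. The $3N$ corners form a single cycle. The completion of the quotient is a compact orbifold with one geodesic boundary component, onto which the edges spiral. Making this boundary a mirror gives a cocompact group
\[
\Gamma=\langle s_1,\dots,s_{N+2},r_0\mid s_i^2,\ r_0^2,\ [r_0,\gamma]\rangle,\qquad\gamma=s_1\cdots s_{N+2}.
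\]
We normalize so that $\gamma(z)=\lambda^{3N}z$, $r_0(z)=-\bar z$, and the edges ending at $\infty$ are the lines $\re z=\pm\lambda^j$, $j\in\Z$.

The plane $\HH^2$ is a union of ideal triangles and mirrors. The triangles with vertex $\infty$ form the \emph{standard fan}, and their sides opposite $\infty$ are its \emph{bases}. A \emph{fan} is a $\Gamma$-translate of the standard fan. Every point has a neighborhood which meets only triangles of one fan. Endpoints of mirrors are called \emph{special}. We put $K=\{x\in\R:1\le|x|\le\lambda^{3N}\}$.

We next assign a weight to each edge of the orbifold. Set
\[
\tau_i=\tau\min\big(1,\ (i-1)/\sqrt N,\ (N-i)/\sqrt N\big).
\]
Give weight $\tau_{i+1}-\tau_i$ to the diagonal between $T_i$ and $T_{i+1}$, and weight $0$ to the sides. The cycle of corners runs along one side of the zigzag strip and back along the other. The partial sum of the weights crossed is $\tau_i$ at the corners of $T_i$ on the way out, and $-\tau_i$ on the way back. Perturb the weights very slightly so that all are nonzero and their sum around the cycle is still zero.

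The partial sums define an even, $\gamma$-invariant step function $\log\mu(x)$, whose jump at $\lambda^j$ is the weight of that edge. Its jumps are $o(1)$ and $|\log\mu|\le\tau+o(1)$. It is $\tau+o(1)$ and $-\tau+o(1)$ on asymptotically equal halves of each period. Solve
\[
u'(x)=u(x)\widehat X_{\mu(x)},\qquad u(0)=1 .
\]
Since $\lambda^{3N}\to1$, the velocity converges weakly to $\widehat W$. Hence
\begin{equation}\label{eq:average}
u(x)\to e^{x\widehat W}\quad\text{locally uniformly.}
\end{equation}

For a triangle $T$ of the standard fan lying above $x$, put
\begin{equation}\label{eq:beta}
\beta(T)=u(x)\,m(\mu(x))\,e^{-xE^+}.
\end{equation}
This does not depend on the choice of $x$. We extend $\beta$ to all triangles by requiring
\[
\beta(hT)^{-1}\beta(hT')=\iota(h)\,\beta(T)^{-1}\beta(T')\,\iota(h)^{-1}
\]
for $h\in\Gamma$ and $T,T'$ in the standard fan. The rule holds for $h=\gamma,r_0$ by the symmetries of $\mu$.

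Two triangles share two fans only when they are adjacent. For triangles adjacent along $\re z=\lambda^j$, the transition from left to right is the conjugate of $m(e^\sigma)$ by $e^{\lambda^jE^+}$, where $\sigma$ is the weight of the edge. Viewing the edge from its other end exchanges the two triangles and conjugates $m$ by $w$, so the two rules agree. As $\HH^2$ is simply connected, $\beta$ is well defined. We obtain $\rho\colon\Gamma\to\pm G$ with
\[
\beta(hT)=\rho(h)\beta(T)\iota(h)^{-1},\qquad\rho(\gamma)=a(\lambda^{3N}),\qquad\rho(r_0)=r .
\]

\begin{proposition}\label{prop:two}
For large $N$, the representation $\rho$ is $2$-Anosov. Uniformly for $|x|\le2$, the plane $\xi^2(x)$ is within $o(1)$ of the image of the bottom plane under $e^{x\widehat W}$.
\end{proposition}

\begin{proof}
For $z\in T$, put $f(z)=\beta(T)\iota(h_z)$, where $h_z$ is an isometry taking $i$ to $z$. On the standard fan, $f(x+iy)=u(x)a(y)$ up to bounded right factors. We use this formula and equivariance to define $f$ on the mirrors.

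The normalized increments of $u$, as in Lemma~\ref{lem:horo}, are bounded. The upper right $2\times2$ block of such an increment has symmetric part $\frac12X^*X$, where $X$ is the mean of $X_\mu$ over the interval in question. By Lemma~\ref{lem:key}(i), with $\tau$ slightly increased, this part is uniformly positive definite. So $p_2$ is bounded away from zero, and $u(x)a(y)$ is $2$-Morse with constants independent of $N$. The same holds for the Fuchsian map $\iota(h_z)$.

Fix $L$, and consider a ball of radius $L$ about $z$. Suppose first that $z$ is on a mirror, or is more than $L+3$ from the center of its triangle. Move $z$ by $\Gamma$ to the standard mirror or to a spike at $\infty$. The triangle above $x$ has width between $(1-\lambda^{-1})|x|$ and $(\lambda-1)|x|$, so for large $N$ the ball lies above all bases. There $f$ has the form just discussed.

Otherwise the ball meets a number of edges bounded in terms of $L$. Indeed, seen from the center of a triangle, our tessellation converges to the Farey tessellation. The weights tend to zero, so on this ball $f$ is close to a translate of the Fuchsian map.

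By (F2), $f$ is $2$-Morse for large $N$, with uniform constants. Finally, for small fixed $y$ and large $N$, the plane $U_2(f(x+iy))$ is close to the image of the bottom plane under $u(x)$. The last assertion follows from (F1) and \eqref{eq:average}.
\end{proof}

\subsection{Nested cones}
In this subsection a \emph{half-plane} is always bounded by an edge. Let $H$ be a half-plane, $T$ a triangle adjacent to its edge, and $h$ an isometry taking $\{\re z>0\}$ to $H$. Put
\[
\cC(H)=\beta(T)\iota(h)\cC .
\]
By \eqref{eq:cone}, this cone is independent of the choices and is equivariant. The cones of complementary half-planes pair nonnegatively.

A geodesic crossing a triangle turns left or right around one of its vertices. A maximal sequence of turns around one vertex is a \emph{run}. A run may cross a mirror, and a compact segment meets only finitely many runs.

\begin{lemma}\label{lem:nest}
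If $H'\subset H$, then $\cC(H')\subset\cC(H)$. If there are at least six complete runs between their edges, then $\cC(H')\setminus\{0\}$ lies in the interior of $\cC(H)$.
\end{lemma}

\begin{proof}
In the standard fan, $\cC(\{\re z>x\})=u(x)\cC$. For $x<x'$, the matrix $u(x)^{-1}u(x')-1$ maps $\cC$ into $\cC$ by \eqref{eq:cone}. This gives nesting within a fan, and hence in general.

Follow a nonzero vector $(t,n,b)\in\cC$ outward from $H'$ to $H$. Passing through a triangle applies $e^{E^+}$ or $e^{E^-}$, according to the turn, where
\[
e^{E^+}(t,n,b)=(t+X_1^*n+b,\ n+X_1b,\ b)
\]
and symmetrically for $e^{E^-}$. Crossing an edge applies some $a(y)m(\mu)$ with $\mu\neq1$. By the first paragraph, each of the conditions $t_i>0$, $b_i>0$, $n\in\operatorname{int}\cD$ persists once it holds, also across mirrors.

We have $X_1^*n\ne0$ for $n\in\cD\setminus\{0\}$, since $X_1(e_1+e_2)\in\operatorname{int}\cD$. So after two runs $t_i,b_i>0$ for some $i$. The next two runs contain two adjacent triangles. These add to $n$ positive multiples of $m(\mu)X_1e_i$ and $X_1e_i$. These vectors span different rays of the round cone $\cD$, so $n$ becomes interior. Two more runs make $t$ and $b$ interior.
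\end{proof}

We attach a cone $J(x)$ to every boundary point. Put
\[
J(\infty)=\{(t,0,0):t\in Q\Sigma\},\qquad J(0)=\{(0,0,b):b\in\Sigma\},
\]
and extend equivariantly to all special points. For other $x$, let $J(x)$ be the intersection of the $\cC(H)$ over the half-planes $H$ having $x$ in their ideal boundary. Distances between rays are measured on the unit sphere of $V$. Let $\cE$ be the set of rays spanned by the vectors
\[
e^{\pm\widehat W}(0,0,b)=(\tfrac12Qb,\ \pm Wb,\ b),\qquad b\in\R^2_+\setminus\{0\}.
\]

\begin{lemma}\label{lem:local}
Let $N$ be large, and let $T$ be a triangle of the standard fan.
\begin{enumerate}
\item[(i)] The rays of $J(0)$ and $J(\infty)$ are interior to the cone of the half-plane above the base of $T$.
\item[(ii)] Suppose that $T$ lies above $K$. Then the cone of the half-plane below its base is within $o(1)$ of $\cE$. So is $J(x)$ for every $x\in K$.
\end{enumerate}
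\end{lemma}

\begin{proof}
Using $\gamma$ and $r_0$, assume that $T$ lies above $[x,x+\ell]\subset[1,\lambda^{3N}]$. Thus $x\to1$ and $\ell\to0$. Let $\mu$ be the value on this interval, and put $\phi=u(x)m(\mu)a(\ell)$. The cones below and above the base are $\phi e^{E^-}\cC$ and $\phi e^{E^-}r\cC$.

The cone $\phi^{-1}J(\infty)$ stays in a fixed compact set of rays of the open top quadrant. By \eqref{eq:average}, $u(x)^{-1}(0,0,b)$ has top component $\frac12Qb+o(1)$ for unit $b$. Hence
\begin{equation}\label{eq:close}
\phi^{-1}J(0)\text{ is within $o(1)$ of }\phi^{-1}J(\infty).
\end{equation}
For $t$ in the open quadrant, $e^{-E^-}(t,0,0)=r(t,X_1t,t)$ is interior to $r\cC$. This proves (i).

The bottom component of a nonzero vector of $e^{E^-}\cC$ is a nonzero vector of $\R^2_+$. So $\phi$ takes any ray within $o(1)$ of $e^{E^-}\cC$ to a ray within $o(1)$ of $\cE$. This proves the first assertion of (ii).

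It remains to show that $\phi^{-1}J(p)$ is within $o(1)$ of $e^{E^-}\cC$ for each $p\in[x,x+\ell]$. If $p$ is not special, or is a vertex of $T$, containment holds by definition. If $p$ is the other end of the mirror at a vertex of $T$, apply \eqref{eq:close} to the fan at that vertex, which also contains $T$. For any other special $p$, the whole fan of its mirror lies below the base of $T$. Containment then follows from (i) and Lemma~\ref{lem:nest}.
\end{proof}

In particular, for large $N$ the rays in Lemma~\ref{lem:local}(ii) have top component interior to $Q\Sigma$ and bottom component interior to $\Sigma$. Their images under $\rho(\gamma)^j$ therefore accumulate in $J(\infty)$ as $j\to+\infty$, and in $J(0)$ as $j\to-\infty$.

\begin{proposition}\label{prop:J}
For large $N$ the following hold.
\begin{enumerate}
\item[(i)] If $x$ is not special, then $J(x)$ is a single ray.
\item[(ii)] The set $\Lambda=\{(x,l):\ l\text{ is a ray of }J(x)\}$ is compact and $\Gamma$-invariant.
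\item[(iii)] If $x\ne y$, then $\langle v,v'\rangle>0$ for all nonzero $v\in J(x)$ and $v'\in J(y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) A ray to $x$ makes infinitely many runs. For each run it enters a fan through one base and leaves through another. Up to $\Gamma$, the corresponding half-planes are $H\supset\gamma^jH'$, where $H$ is above a base over $K$ and $H'$ is below a base over $K$. By Lemma~\ref{lem:local} and the remark after it, $\cC(\gamma^jH')$ has uniformly bounded Hilbert diameter in $\cC(H)$ for all large $|j|$. This leaves finitely many $\Gamma$-types of runs.

If eventually only these types occur, there are finitely many types of blocks of six runs. Each gives an inclusion of finite Hilbert diameter by Lemma~\ref{lem:nest}. In either case Birkhoff's theorem shows that the nested cones shrink to a ray.

(ii) Let $H$ be a half-plane, and let $y$ be an ideal point of $H$ which is not an endpoint of either mirror asymptotic to the edge of $H$. Then
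\begin{equation}\label{eq:interior}
J(y)\setminus\{0\}\subset\operatorname{int}\cC(H).
\end{equation}
This follows from Lemma~\ref{lem:nest} if $y$ is not special, and from Lemma~\ref{lem:local}(i) and nesting if it is. Hence $\Lambda$ is closed over the non-special points. It is closed over $0$ and $\infty$ by the remark after Lemma~\ref{lem:local}, and over the other special points by invariance.

(iii) If $x$ is not special, apply \eqref{eq:interior} to a small half-plane around $x$ and to its complement. If $\{x,y\}=\{0,\infty\}$, use that $\Sigma$ has angle $\pi/3$. In the remaining case we may assume that $x\in\{0,\infty\}$ and $y\in K$, and the assertion follows from the same remark.
\end{proof}

\subsection{Making the closed leaf regular}
Fix a large $N$. The representation $\rho$ is not $1$-Anosov, because $\rho(\gamma)$ is scalar on the top plane. We repair this with a prescribed perturbation of $\rho(\gamma)$.

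Let $A\in\mathfrak{sl}(2,\R)$ be nonzero and $Q$-symmetric, with a negative eigenvalue whose eigenline in the bottom plane meets the interior of $\Sigma$. For $s\ge0$, the element $e^{sA}$ maps $J(\infty)$ into itself, and $e^{-sA}$ maps $J(0)$ into itself.

\begin{proposition}\label{prop:perturb}
There are representations $\rho_\delta\colon\Gamma\to\pm G$ with $\rho_\delta\to\rho$ as $\delta\to0$ and $\rho_\delta(\gamma)=\rho(\gamma)e^{\delta A}$. For every $\varepsilon>0$ and all sufficiently small $\delta>0$, the representation $\rho_\delta$ is Borel Anosov, and each point of the graph of its limit map $\xi^1_\delta$ is within $\varepsilon$ of $\Lambda$, up to sign.
\end{proposition}

\begin{proof}
\emph{Existence.} Consider the map $(g_i)\mapsto\prod g_i\rho(s_i)g_i^{-1}$ from $G^{N+2}$ to $G$. The cokernel of its differential at the identity is dual, under the Killing form, to the centralizer of the $\rho(s_i)$ in $\mathfrak g$. This centralizer preserves the attracting planes at the three vertices of a triangle. After conjugation, it therefore lies in $\mathfrak{gl}_2$ and annihilates $X_1$. Since $X_1$ has distinct roots, the centralizer is zero, and the map is a submersion. We can thus deform the $\rho(s_i)$ to obtain the required product. We keep $\rho_\delta(r_0)=r$, which commutes with that product. For small $\delta$, the representation $\rho_\delta$ is $2$-Anosov by (F1).

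\emph{Steps.} Choose $\varepsilon_0>0$ such that the endpoints of every geodesic meeting a fixed compact fundamental domain are at least $4\varepsilon_0$ apart. We also require that $K$ be at distance at least $4\varepsilon_0$ from $\{0,\infty\}$. Let $O_\varepsilon(x)$ be the fiber over $x$ of the $\varepsilon$-neighborhood of $\Lambda$, for the maximum metric. Shrink $\varepsilon<\varepsilon_0$ so that:
\begin{itemize}
\item the closures of $O_\varepsilon(x)$ and $O_\varepsilon(y)$ pair uniformly positively whenever $d(x,y)\ge\varepsilon_0$;
\item for $x\in K$, the top and bottom components of the rays of $O_\varepsilon(x)$ are uniformly interior to $Q\Sigma$ and $\Sigma$.
\end{itemize}
Call $g\in\Gamma$ a \emph{step at $x$} if it contracts the $\varepsilon_0$-ball about $g^{-1}x$ by a factor at most $1/2$, and
\[
\rho_\delta(g)\,O_\varepsilon(g^{-1}x)\subset O_{\varepsilon/2}(x).
\]

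Suppose that $x$ is not special. Choose $g_n\to\infty$ such that the $g_n$-translates of the fundamental domain meet the ray from $o$ to $x$. Pass to a subsequence for which $g_n^{-1}o\to y$, $g_n^{-1}x\to x'$ and $\rho(g_n)/\|\rho(g_n)\|\to P$. Then $d(x',y)\ge4\varepsilon_0$, and $P$ vanishes on $\xi^2(y)^\perp$.

Let $p\ne y$ be special. The cone $J(p)$ spans $\xi^2(p)$, which is complementary to $\xi^2(y)^\perp$. By Proposition~\ref{prop:J}, $P$ maps $J(p)$ into the single ray $J(x)$. Hence $P=v^+\langle v^-,\cdot\rangle$ with $v^+\in J(x)$. The adjoint of $P$ is a limit of positive multiples of $\rho(g_n)^{-1}$. Applying it to $J(p)$ shows that $v^-\in J(y)$. Thus $P$ sends all rays of $O_\varepsilon$ over points near $x'$ to the ray of $v^+$. It follows that some $g_n$ is a step at every point near $x$, for all small $\delta$.

Now suppose that $x=h\infty$; the case $x=h0$ is symmetric. Every point near $x$, other than $x$, is $h\gamma^jx'$ with $x'\in K$ and $j$ large. For $v\in O_\varepsilon(x')$, the top component of $\rho_\delta(\gamma)^jv$ lies in $Q\Sigma$. It dominates the other components as $j\to\infty$, uniformly for small $\delta\ge0$. So $h\gamma^j$ is a step at that point.

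By compactness, there is a finite set $Z$ of special points such that, for all small $\delta>0$, there is a step at every point outside $Z$. We may also assume that, for $x\in Z$, the attracting eigenray at $x$ of the corresponding conjugate of $\rho_\delta(\gamma)^{\pm1}$ lies in $O_\varepsilon(x)$.

\emph{Attracting lines.} Given $x=x_0$, choose successively a step $g_j$ at $x_{j-1}$, and put $x_j=g_j^{-1}x_{j-1}$ and $h_j=g_1\cdots g_j$. If the process stops in $Z$, we obtain an attracting line at $x$ represented in $O_\varepsilon(x)$.

Otherwise $h_j$ contracts the $\varepsilon_0$-ball about $x_j$ by $2^{-j}$. So $h_jo\to x$ within bounded distance of a ray. The convex hulls of the sets $O_\varepsilon(x_j)$ are uniformly properly convex and contain $\varepsilon$-balls. Each step maps one hull onto a set of uniformly bounded Hilbert diameter in the preceding hull. By Birkhoff's theorem, the images of the hulls under $\rho_\delta(h_j)$ shrink to a ray. Hence $\alpha_1(\rho_\delta(h_j))\to\infty$, and this ray spans an attracting line at $x$. It lies in the closure of $O_\varepsilon(x)$.

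The lines found at points at least $\varepsilon_0$ apart are not orthogonal. By Lemma~\ref{lem:ss}, $\rho_\delta$ is $1$-Anosov, and by (F1) these lines are the values of $\xi^1_\delta$.
\end{proof}

\subsection{One-ended examples}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $A$ act on the bottom plane $\C$ by $b\mapsto-\bar b$, and write $k_i=k_{\theta_i}$. Apply Proposition~\ref{prop:perturb} to $k_i^{-1}Ak_i$, and conjugate the resulting representation by $k_i$. We obtain Borel Anosov representations $\rho_1,\dots,\rho_q$ of $\Gamma$ with the common value
\[
\rho_i(\gamma)=a(\lambda^{3N})e^{\delta A}.
\]
Choose $\delta=\delta(N)$ so small that $\delta/\log\lambda\to0$, the error $\varepsilon$ in Proposition~\ref{prop:perturb} tends to zero, and the perturbation moves $\xi^2$ by $o(1)$.

We claim that, for large $N$, the transversality hypothesis of Lemma~\ref{lem:amalgam} holds for $k=1$ and $k=2$. Suppose that it fails along a sequence $N\to\infty$, at a point $x$ for $\rho_i$ and a point $x'$ for $\rho_j$. By symmetry and $\gamma$-invariance, assume that $x\in K$ and $|x'|\le|x|$. Pass to a subsequence with $x\to s=\pm1$ and $x'\to s'$.

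By Proposition~\ref{prop:two} and Lemma~\ref{lem:local}(ii), the plane at $x$ converges to $k_ie^{s\widehat W}\C$. After a further extraction, the line at $x$ converges to the span of $k_ie^{s\widehat W}b$, with $b\in\R^2_+\setminus\{0\}$. To find the limits at $x'$, write it as a negative power of $\gamma$, or the identity, applied to a point of $K$. If $s'\ne0$, the $A$-part of this power tends to the identity. The limits are then $k_je^{s'\widehat W}\C$ and the span of $k_je^{s'\widehat W}b'$, with $b'\in\R^2_+\setminus\{0\}$. If $s'=0$, the same formulas hold with $b'\in\Sigma\setminus\{0\}$.

By \eqref{eq:pair}, the two limit planes pair nondegenerately, since $\zeta\ne0$. If $s'\neq0$, the two limit lines pair positively by \eqref{eq:narrow}. If $s'=0$, they pair positively because $|\arg(\zeta b\overline{b'})|\le\frac\pi{12}+\frac\pi{12}+\frac\pi6$. Since transversality is open, this is a contradiction, and the claim follows.

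Fix such an $N$. Cyclic subgroups of surface groups are separable \cite{Sco}. So $\Gamma$ has closed orientable surface subgroups for which the axis of $\gamma$ projects to a simple closed geodesic $c$ with an arbitrarily wide collar. We have $\pi_1(c)\subset\langle\gamma\rangle$, since the stabilizer of the axis is $\langle\gamma,r_0\rangle$. Lemma~\ref{lem:amalgam} gives a representation $\Gamma_q\to G$ which is $1$- and $2$-Anosov, and hence Borel Anosov. It is faithful because $\Gamma_q$ is torsion-free.

An amalgam of one-ended groups along an infinite subgroup is one-ended. The group $\Gamma_q$ contains a closed surface group of infinite index, so it is not virtually a surface group. Finally, the pair $\{\gamma^\pm\}$ separates $\partial_\infty\Gamma_q$ into at least $2q$ components. For a fixed one-ended hyperbolic group, the number of complementary components of a pair of boundary points is bounded \cite{Bow}. Hence infinitely many homeomorphism types of boundary occur, and so do infinitely many quasi-isometry classes.
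\end{proof}

\section{Borel Morse embeddings of hyperbolic spaces}\label{sec:morse}

Write $d=4k+e$, where $e\in\{0,\pm1\}$ and $k$ is a positive multiple of $2^{6n}$. By the Radon--Hurwitz theorem there is a linear map $R\colon\R^{12n}\to M_k(\R)$ with $R(v)^TR(v)=|v|^2I$.

\subsection{A family of transverse unipotents}
We use blocks of sizes $(k,m,k)$, where $m=2k+e$, and number the coordinates of the last block from the end. Let $f_1,\dots,f_m$ be the basis of the middle block. Define $E\colon\R^k\to\R^m$ and $P\colon\R^m\to\R^k$ by
\[
Ee_l=f_l+f_{m+1-l},\qquad Pf_l=Pf_{m+1-l}=\tfrac12e_l\qquad(1\le l\le k),
\]
and $Pf_{k+1}=0$ if $e=1$. Then $PE=I$. For $v\in\R^{12n}$ and a skew-symmetric matrix $S$, put
\[
B(v,S)=\begin{pmatrix}0&R(v)^TP&S\\0&0&ER(v)\\0&0&0\end{pmatrix}.
\]
These matrices form a two-step nilpotent Lie algebra.

\begin{lemma}\label{lem:minors}
If $v\ne0$, then $p_j(\exp B(v,S))\ne0$ for all $1\le j\le d/2$.
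\end{lemma}

\begin{proof}
A matrix with positive definite symmetric part has nonzero principal minors. This class of matrices is closed under inversion and congruence. The upper right block of $\exp B(v,S)$ is $T=\frac12|v|^2I+S$, which belongs to the class. This settles $j\le k$.

Let $j=k+i$ with $2i\le m$. The first $i$ and last $i$ coordinates of the middle block are disjoint. Taking a Schur complement shows that $p_j$ is, up to sign, $\det T$ times the leading $i\times i$ minor of $\frac12R(v)T^{-1}R(v)^T$. This matrix also belongs to the class.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main2}}
Identify $\R^{12n}$ with $(\C^n)^6$. For $j\in\Z$ and $x\in\R^n$, let $\varphi_j(x)$ be the vector $(e^{i2^jx_1},\dots,e^{i2^jx_n})$, placed in the factor numbered $j\bmod6$. Fix a traceless diagonal matrix $D'$ with strictly decreasing entries. For small $\eta\ge0$, put
\[
D=\tfrac13\diag(I_k,0,-I_k)+\eta D',\qquad a(y)=y^D,\qquad B_j(x)=\Ad(a(2^{-j}))\,B(\varphi_j(x),0).
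\]
We take $\eta$ so small that the eigenvalues of $\operatorname{ad}D$ on the blocks $(1,2)$ and $(2,3)$ lie in $[\frac14,\frac25]$. With $\Delta_j=B_j(x')-B_j(x)$, define
\begin{equation}\label{eq:Z}
Z(x,x')=\sum_j\Delta_j+\frac12\sum_j\Big[\Delta_j,\ B_j(x)+\sum_{l>j}\big(B_l(x)+B_l(x')\big)\Big].
\end{equation}
Block strictly upper triangular matrices form a two-step nilpotent algebra. So when the indices are restricted to a finite interval, the Baker--Campbell--Hausdorff formula shows that \eqref{eq:Z} is the logarithm of
\[
\Big(\prod_je^{B_j(x)}\Big)^{-1}\prod_je^{B_j(x')},
\]
with factors in increasing order of $j$.

Let $x\ne x'$, and choose $j_0$ with $1\le2^{j_0}|x-x'|_\infty<2$. Apply $\Ad(a(2^{j_0}))$ to all terms, and write $\nu=j-j_0$. The conjugated terms satisfy
\[
\begin{aligned}
\|B_j\|,\ \|\Delta_j\|&=O(2^{-\nu/4})&&\text{for }\nu\ge0,\\
\|B_j\|=O(2^{2|\nu|/5}),\quad\|\Delta_j\|&=O(2^{-3|\nu|/5})&&\text{for }\nu\le0 .
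\end{aligned}
\]
Hence the series for $\widetilde Z(x,x')=\Ad(a(2^{j_0}))Z(x,x')$ converges absolutely, uniformly in $x,x'$ and $\eta$. Its sum is bounded and depends continuously on $\eta$, uniformly in $x,x'$. Passing to the limit in the finite products, we see that $u(x)=\exp Z(0,x)$ satisfies
\[
u(x)^{-1}u(x')=\exp Z(x,x').
\]

For $\eta=0$ we have $\widetilde Z(x,x')=B(v,S)$, where $S$ is skew-symmetric and
\[
v=\sum_j2^{-(j-j_0)/3}\big(\varphi_j(x')-\varphi_j(x)\big).
\]
Look at the factor numbered $j_0\bmod6$, and at a coordinate realizing $|x-x'|_\infty$. This gives
\[
|v|\ge2\sin\tfrac12-2\sum_{l\ge1}4^{-l}-2\sum_{l\ge1}16^{-l}>\tfrac1{10}.
\]
By Lemma~\ref{lem:minors}, the matrices $\exp\widetilde Z(x,x')$ lie in a compact set on which no $p_j$ with $j\le d/2$ vanishes. By uniform continuity this remains true for some $\eta>0$.

For that $\eta$, the entries of $D$ are strictly decreasing. Since $2^{j_0}|x-x'|$ is bounded above and below, Lemma~\ref{lem:horo} applies for every $j\le d/2$. Thus $(x,y)\mapsto u(x)a(y)$ is Borel Morse, which proves (i).

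By Bonk--Schramm \cite{BS}, every hyperbolic group embeds quasi-isometrically in some $\HH^{n+1}$. Composing with the map from (i) proves (ii). \qed

\end{document}
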